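\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\prism}{\mathbf{\Delta}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fk}{\mathfrak{k}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fw}{\mathfrak{w}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\BT}{BT}
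\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Win}{Win}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\title{Prismatic Dieudonn\'e Theory over Rings with Enough Prisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that admissible Dieudonn\'e crystals on the classical prismatic site classify $p$-divisible groups over every reduced $\BF_p$-algebra and over every $p$-complete Noetherian ring that is reduced or $p$-torsion-free. For rings in which $p$ is nilpotent, we determine exactly when this classification holds. As an application, we describe $p$-divisible groups over affine varieties with arbitrary singularities by modules with a Frobenius and a connection.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Dieudonn\'e theory aims to describe $p$-divisible groups by modules with a Frobenius. Over a base of characteristic $p$, Grothendieck attached an $F$-crystal to each $p$-divisible group. He asked whether this functor is fully faithful, with essential image the crystals that have an admissible filtration \cite[p.~108]{Gr}. This was proved by de Jong over smooth bases \cite{dJ} and, after work of de Jong and Messing \cite{dJM}, by Lau over $F$-finite local complete intersections \cite{La3}. In general it is false. By an example of Berthelot and Ogus, full faithfulness fails over $\BF_p[x,y]/(x,y)^2$ (see \cite[\S3]{La3}). The difficulty is $p$-torsion in divided power envelopes, and Lau's remedy was to add a divided Frobenius to the data.

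Ansch\"utz and Le Bras \cite{ALB} replaced the crystalline site by the prismatic site of Bhatt and Scholze \cite{BS}. They showed that, over a quasi-syntomic ring $R$, their functor
\[\CM_\prism:\BT(R)\to\DM^{\mathrm{adm}}(R)\]
from $p$-divisible groups to admissible prismatic Dieudonn\'e crystals is an anti-equivalence. Admissibility is a condition on an $F$-crystal, not an extra structure. Among Noetherian rings, their theorem covers the local complete intersections. The first open problem in their paper is to go further, and they expected that this would require replacing admissible crystals by objects with a divided Frobenius.

Hedayatzadeh and Partofard \cite{HP} took a first step. They classified formal $p$-divisible groups over certain quotients $P/(f_1,\dots,f_r)^2$ of perfectoid rings. There are now two classifications over arbitrary bases. Gardner and Madapusi \cite{GM} use $F$-gauges on the derived syntomification, and Hoff and Lau \cite{HL} use displays over the sheared Witt vectors. Both change the target category, and in both the divided Frobenius is part of the data.

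In this paper we show that, for a very large class of rings, the original functor is already an anti-equivalence. We say that a $p$-complete ring $R$ has \emph{enough prisms} if for every $k$ there is a prism $(A,I)$ over $R$ such that $p$ is nilpotent in $A/I$ and the kernel of $R\to A/I$ lies in $p^kR$. When $p$ is nilpotent in $R$, this just says that $R$ is a subring of some $A/I$. Our main result holds for all primes $p$.

\begin{thm}[Theorems \ref{ThmMain} and \ref{ThmSharp}]\label{IntroA}
If $R$ has enough prisms, then $\CM_\prism:\BT(R)\to\DM^{\mathrm{adm}}(R)$ is an anti-equivalence. Conversely, if $p$ is nilpotent in $R$ and $\CM_\prism$ is fully faithful, then $R$ has enough prisms.
\end{thm}

The hypothesis allows arbitrary singularities.

\begin{thm}[Proposition \ref{ProExamples}, Theorem \ref{ThmNoeth} and Example \ref{ExKoblitz}]
Every reduced $\BF_p$-algebra has enough prisms. So does every $p$-complete Noetherian ring that is reduced or $p$-torsion-free. There are finite $\BF_p$-algebras that do not.
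\end{thm}

Thus the theorem of Ansch\"utz and Le Bras holds, with the same site and the same functor, over every Noetherian $p$-adic formal scheme that is flat over $\BZ_p$. It also holds over $\BF_p[x,y]/(x,y)^2$, and over the rings of \cite{HP} with no restriction to formal groups. In characteristic $p$, it gives a positive answer to Grothendieck's question over every reduced base, once the torsion in divided power envelopes is discarded. For varieties this reads as follows.

\begin{thm}[Theorem \ref{ThmCrys}]
Let $R$ be a reduced algebra of finite type over a perfect field $\kappa$ of characteristic $p$. Write $R=P/\Fa$ with $P=W(\kappa)[x_1,\dots,x_n]$, and let $D$ be the $p$-completion of the subring $P[f^j/j!:f\in\Fa,\,j\ge1]$ of $P[1/p]$. Then $\BT(R)$ is anti-equivalent to the category of Dieudonn\'e modules with connection over $D$ that have an admissible filtration.
\end{thm}

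Let us outline the proof of Theorem \ref{IntroA}. By descent we may assume that $R$ is semiperfectoid, and we first assume that $p$ is nilpotent in $R$. Then $R$ has an initial prism $\prism_R$. Its construction involves killing torsion transfinitely often, so it cannot be computed from a presentation of $R$. We therefore use only its universal property. We build an auxiliary prism over $R$, and the map to it produces a surjection from $\prism_R$ to an explicit quotient $\Lambda(R)$ of $\Ainf(R)$. The divided Frobenius is topologically nilpotent on the kernel. Moreover, $\Lambda$ commutes with fiber products $S\times_RS$ for suitable quasi-syntomic rings $S$ mapping onto $R$. This lets us argue in three steps. The functor is essentially surjective because objects lift to $S$. It is full over $R$ because it is essentially surjective over $S\times_RS$. It is faithful over $R$ because it is full over $S\times_RS$. Finally, when $p$ is not nilpotent, we have no initial bounded prism at our disposal, and we treat each bounded prism by a limit argument.

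Several ingredients are due to others. The ring $\Lambda(R)$ is modeled on the sheared Witt vectors of Drinfeld and Lau \cite{BMV,HL}, which extend a construction of Zink. For quasi-regular semiperfect $\BF_p$-algebras, the map from $A_{\mathrm{crys}}$ to the sheared Witt vectors appears in \cite{HL}. We prove what we need about $\Lambda$ from scratch. The Unique Lifting Lemma goes back to Zink and Lau \cite{Zi,La1}. Lifting along a surjection from a better ring is used in \cite{La2,ALB}, and \cite{La2} classifies $p$-divisible groups over balanced semiperfect rings by means of torsion-free lifts. We borrow from \cite{HP} the idea of reducing a prism modulo powers of a Teichm\"uller element. The only classification theorem that we use is that of \cite{ALB}.

\subsection*{Structure of the Paper}
Section \ref{SecReview} reviews prisms and Dieudonn\'e crystals. Section \ref{SecEnough} studies rings with enough prisms. In Section \ref{SecSheared} we define the frame $\Lambda(R)$, and in Section \ref{SecInitial} we compare it with $\prism_R$. Section \ref{SecNilpotent} proves the classification for semiperfectoid rings in which $p$ is nilpotent, and Section \ref{SecGeneral} proves it in general. Section \ref{SecCrys} contains the application in characteristic $p$. Appendix \ref{AppLift} proves the form of the Unique Lifting Lemma that we need.

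\subsection*{Notations and Conventions}
\begin{itemize}
\renewcommand\labelitemi{--}
\item ``$p$-complete'' means $p$-adically complete and separated. A ring is \emph{$p$-nilpotent} if $p$ is nilpotent in it.
\item Prisms are bounded unless we say otherwise. For a prism $(A,I)$ we write $\bar A=A/I$. The Frobenius of a $\delta$-ring is $\vp$.
\item ``qrsp'' means quasi-regular semiperfectoid.
\item $\CO$ is the $p$-completion of $\BZ_p[p^{1/p^\infty}]$, and $w=(p,p^{1/p},\dots)\in\CO^\flat$. We set $\xi=p-[w]$ and $d=\vp(\xi)=p-[w]^p$.
\item $\hW(R)\subset W(R)$ is the ideal of Witt vectors whose components are nilpotent and almost all zero. For an ideal $\Fa\subset R$ we set $\hW(\Fa)=\hW(R)\cap W(\Fa)$.
\item A ring map from a $\delta$-ring to $R$ lifts uniquely to a $\delta$-map to $W(R)$. We use this without comment.
\end{itemize}

\section{Review of Prisms and Dieudonn\'e Crystals}\label{SecReview}

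Let $R$ be a $p$-complete ring. The site $(R)_\prism$ consists of the prisms $(A,I)$ with a map $R\to\bar A$, with the flat topology.

\begin{pro}[{\cite[Lemma 4.8, Propositions 7.2, 7.10 and 7.11]{BS}}]\label{ProBS}\leavevmode
\begin{enumerate}
\item If $A$ is a perfect prism and $B$ is any prism, every map $\bar A\to\bar B$ lifts uniquely to a map of prisms.
\item If $R$ is a $p$-complete quotient of a perfectoid ring, the category of possibly unbounded prisms over $R$ has an initial object $\prism_R$. If $R$ is qrsp, then $R\to\bar\prism_R$ is $p$-completely faithfully flat.
\item If $A$ is a prism and $\bar A\to C$ is a quasi-syntomic cover, there is a faithfully flat map of prisms $A\to B$ with a $p$-completely faithfully flat $\bar A$-algebra map $C\to\bar B$.
\end{enumerate}
\end{pro}

We use $\prism_R$ only when $R$ is qrsp or $p$-nilpotent. In both cases it is bounded.

By a \emph{semiperfectoid $\CO$-algebra} we mean a $p$-complete $\CO$-algebra $R$ such that Frobenius is surjective on $R/p$. Set $R^\flat=\varprojlim_\vp R/p$ and $\Ainf(R)=W(R^\flat)$. Fontaine's map $\theta:\Ainf(R)\to R$, $[t]\mapsto t^\sharp$, is surjective and kills $\xi$. We apply Proposition \ref{ProBS}(1) to the perfect prism $(\Ainf(R),\xi)$ and twist by $\vp^{-1}$. This shows that a prism over $R$ is the same as a $\delta$-$\Ainf(R)$-algebra $B$ such that
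\begin{equation}\label{EqPrism}
\begin{gathered}
B\text{ is derived $(p,d)$-complete and $d$-torsion-free,}\\
B/d\text{ has bounded $p^\infty$-torsion, and }\vp(\Ker\theta)\subset dB.
\end{gathered}
\end{equation}
The structure map $R\to\bar B=B/d$ sends $\theta(x)$ to $\vp(x)$.

\begin{dfn}
A \emph{frame} is a $\delta$-$\Ainf(\CO)$-algebra $A$ with an ideal $\Fil A\ni\xi$ and a $\vp$-linear map $\vp_1:\Fil A\to A$, such that $\vp_1(\xi)=1$ and $\Fil A+pA$ lies in the Jacobson radical. Then $\vp=d\vp_1$ on $\Fil A$. Morphisms of frames preserve all the data.

A \emph{window} over $A$ is a finite projective $A$-module $M$ with a submodule $\Fil M$ and $\vp$-linear maps $F:M\to M$ and $F_1:\Fil M\to M$. We require that $F_1(am)=\vp_1(a)F(m)$ for $a\in\Fil A$, and that there is a \emph{normal decomposition}. This means a decomposition $M=M_1\oplus M_0$ such that $\Fil M=M_1\oplus(\Fil A)M_0$ and $\Psi=F_1|_{M_1}\oplus F|_{M_0}$ is a $\vp$-linear isomorphism. Every triple $(M_1,M_0,\Psi)$ defines a window. We denote the category of windows by $\Win(A)$.
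\end{dfn}

A prism $B$ as in \eqref{EqPrism} is a frame, with $\Fil B=\CN_B:=\vp^{-1}(dB)$ and $\vp_1=\vp/d$. A window over $B$ satisfies $\Fil M=F^{-1}(dM)$ and $F_1=F/d$. So $\Win(B)$ is a full subcategory of the category of pairs $(M,F)$.

\begin{dfn}
A \emph{Dieudonn\'e crystal} over a $p$-complete ring $R$ is a crystal $\CM$ of finite projective modules on $(R)_\prism$ with a $\vp$-linear endomorphism $F$ whose linearization has cokernel killed by $I$. It is \emph{admissible} if $(\CM(B),F)$ is a window whenever $R\to\bar B$ factors through a semiperfectoid $\CO$-algebra. The admissible crystals form a full subcategory $\DM^{\mathrm{adm}}(R)$. For $G\in\BT(R)$ we set
\[\CM_\prism(G)=\mathcal{E}xt^1_{(R)_\prism}(G,\CO_\prism),\]
where $G[p^n]$ is regarded as the sheaf $A\mapsto G[p^n](\bar A)$. This commutes with base change in $R$.
\end{dfn}

\begin{thm}[{\cite[Propositions 4.29 and 4.69, Theorems 4.71 and 4.74]{ALB}}]\label{ThmALB}
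Let $S$ be a qrsp $\CO$-algebra. For $G\in\BT(S)$ the sheaf $\CM_\prism(G)$ is a Dieudonn\'e crystal, and $G\mapsto\CM_\prism(G)(\prism_S)$ is an anti-equivalence $\BT(S)\to\Win(\prism_S)$.
\end{thm}

By \cite[Proposition 4.29]{ALB}, our notion of admissibility agrees with theirs over quasi-syntomic rings.

\begin{dfn}
A map $S\to R$ of semiperfectoid $\CO$-algebras is a \emph{presentation} if $\Ainf(S)\to\Ainf(R)$ and $\Ker\theta_S\to\Ker\theta_R$ are surjective, and $S$ is Henselian along the kernel $\Fa$ of $S\to R$. In that case $\Fa=\theta(W(\Fn))$, where $\Fn=\Ker(S^\flat\to R^\flat)$, and each $S/p^k\to R/p^k$ is again a presentation.
\end{dfn}

\begin{lem}\label{LemPres}
Every semiperfectoid $\CO$-algebra $R$ has a presentation $S\to R$ with $S$ qrsp and $p$-torsion-free. Every $p$-divisible group lifts along every presentation.
\end{lem}

\begin{proof}
Take variables $X_t$ for $t\in R^\flat$, and $Y_x$ for $x=\sum_ip^i[x_i]\in\Ker\theta$. Let $S_0$ be the $p$-completion of
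\[\CO\langle X_t^{1/p^\infty}\rangle[Y_x^{1/p^\infty}]\Big/\Big(Y_x+\sum_{i\ge1}p^iX_{x_i}\Big).\]
This ring is obtained from a $p$-torsion-free perfectoid ring by extracting roots, so it is qrsp and $p$-torsion-free. Map it to $R$ by sending $X_t^{1/p^n}$ to $(t^{1/p^n})^\sharp$ and $Y_x^{1/p^n}$ to $(x_0^{1/p^n})^\sharp$. Both surjectivity conditions hold by construction. Let $S$ be the $p$-completed Henselization of $S_0$ along the kernel. The second assertion holds for every Henselian pair \cite[\S4.6]{ALB}.
\end{proof}

A \emph{root cover} of a $p$-complete ring $R$ is the $p$-completion $R'$ of $R[X_i^{1/p^\infty}]/(X_i-r_i)$, for a family of elements $r_i\in R$ such that $R'$ can be made a semiperfectoid $\CO$-algebra. The family of all elements of $R$ has this property. The terms of the completed \v Cech nerve of $R\to R'$ are semiperfectoid $\CO$-algebras as well.

\begin{lem}\label{LemDescent}
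Both $p$-divisible groups and Dieudonn\'e crystals satisfy descent along root covers. For every $p$-complete $R$ and every $G\in\BT(R)$, we have $\CM_\prism(G)\in\DM^{\mathrm{adm}}(R)$.
\end{lem}

\begin{proof}
For $p$-divisible groups, use flat descent modulo each $p^k$. By Proposition \ref{ProBS}(3), every prism over $R$ is covered by a prism over $R'$. Finite projective modules satisfy flat descent on prisms \cite[Proposition 2.7]{BS2}, and this gives descent for crystals. The last assertion thus reduces to semiperfectoid $\CO$-algebras. There it follows from Lemma \ref{LemPres} and Theorem \ref{ThmALB} by base change.
\end{proof}

\section{Rings with Enough Prisms}\label{SecEnough}

For a $p$-complete ring $R$, let $\Fk_m(R)$ be the intersection of the kernels of $R\to\bar A$, taken over all prisms $A$ over $R/p^m$. These ideals contain $p^m$, decrease with $m$, and are functorial in $R$.

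\begin{lem}\label{LemOnePrism}
The ideal $\Fk_m(R)$ is the kernel of $R\to\bar A$ for a single prism $A$ over $R/p^m$. If $R\to R'$ is a quasi-syntomic cover modulo $p^m$, then $\Fk_m(R')=\Fk_m(R)R'$.
\end{lem}

\begin{proof}
By Proposition \ref{ProBS}(3), each prism $A$ has a faithfully flat cover $B$ such that $\bar B$ is an $\CO$-algebra. The ideal of $B$ is then generated by $d$. A product of such prisms over $R/p^m$ is again a prism, which proves the first claim. For the second, $R'/\Fk_m(R)R'$ embeds in $R'\otimes_R\bar A$ by flatness, and this ring embeds in some $\bar B$ by Proposition \ref{ProBS}(3).
\end{proof}

So the definition given in the introduction can be restated as follows.

\begin{dfn}
The ring $R$ has \emph{enough prisms} if for every $k$ there is an $m$ with $\Fk_m(R)\subset p^kR$.
\end{dfn}

\begin{pro}\label{ProExamples}
The following rings have enough prisms:
\begin{enumerate}
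\item quasi-syntomic rings that are $p$-nilpotent or $p$-torsion-free;
\item reduced $\BF_p$-algebras;
\item $D$ and $D/p^m$, for any $p$-complete and $p$-torsion-free $\delta$-ring $D$;
\item the $p$-completion of $P/(f_1,\dots,f_r)^2$, where $P$ is a $p$-torsion-free perfectoid ring and $f_1,\dots,f_r$ is a regular sequence modulo $p$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) A $p$-nilpotent quasi-syntomic ring embeds in a root cover. That cover is qrsp, so Proposition \ref{ProBS}(2) applies. In the torsion-free case, apply this modulo each $p^m$.

(2) Use the prism $(W(R_{\mathrm{perf}}),p)$.

(3) The $\delta$-ring $D[T]/(T^m)$, with $\vp(T)=T^p$ and the ideal $(p-T)$, is a prism with quotient $D/p^m$.

(4) Modulo $p^m$, the ring embeds in the product over $i$ of the qrsp rings $P/(p^m,f_i^2,f_j:j\ne i)$.
\end{proof}

Part (3) applies to every quotient of a polynomial ring over $\BF_p$ by monomials.

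\begin{thm}\label{ThmNoeth}
Let $R$ be a $p$-complete Noetherian ring. Assume that $R_\Fp$ is a complete intersection for every associated prime $\Fp$ of $R$ that contains $p$. Then $R$ has enough prisms. In particular, this holds if $R$ is reduced or $p$-torsion-free.
\end{thm}

\begin{proof}
\emph{Step 1.} Let $C$ be finite and flat over a Cohen ring $W_0$, with $C[1/p]$ local. We claim that $\bigcap_m\Fk_m(C)=0$.

Write $C[1/p]=K\oplus N$, where $N$ is the nilradical and $K$ is a finite extension of $K_0=W_0[1/p]$. Let $e\in K\otimes_{K_0}K$ be the diagonal idempotent. The formula $a+x\mapsto a\otimes1+e(1\otimes x)$ defines an injective ring map $K\oplus N\to K\otimes_{K_0}(K_0\oplus N)$. For a $W_0$-lattice $N_1\subset N$, set $N_0=\sum_{j\ge1}p^{1-j}N_1^j$. This is a lattice with $N_0^2\subset pN_0$. So $D=W_0\oplus N_0$ is a ring, and a Frobenius lift on $W_0$, extended by zero on $N_0$, makes it a $\delta$-ring. If $N_1$ is large enough, $C$ embeds in $\CO_K\otimes_{W_0}D$. Since $\CO_K$ is syntomic over $W_0$, Lemma \ref{LemOnePrism} and the proof of Proposition \ref{ProExamples}(3) give $\Fk_m(\CO_K\otimes_{W_0}D)=(p^m)$. The claim follows.

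\emph{Step 2.} Let $C$ be a $p$-torsion-free complete Noetherian local ring of residue characteristic $p$. A nonzero element of $C$ stays nonzero in $C[1/p]/\Fq^j$ for some maximal ideal $\Fq$ of $C[1/p]$ and some $j$. The image of $C$ in this ring is $p$-torsion-free of dimension one, so Step 1 applies to it. Hence $\bigcap_m\Fk_m(C)=0$. By Chevalley's lemma, every power of the maximal ideal of $C$ contains some $\Fk_m(C)$.

\emph{Step 3.} Let $R$ be $p$-torsion-free. By primary decomposition, $R/p^k$ embeds in $\prod_\Fp\widehat{R_\Fp}/(p^k,\Fp^r)$ for large $r$, where $\Fp$ runs over the associated primes of $R/p^k$. By Step 2, $\Fk_m(R)\subset p^kR$ for large $m$.

\emph{Step 4.} In general, $R[p^\infty]$ embeds in $\prod_\Fp R_\Fp$, where $\Fp$ runs over the associated primes of $R$ containing $p$. These $R_\Fp$ are Artinian complete intersections, so they are $p$-nilpotent and quasi-syntomic. Take $k$ so large that $p^k$ kills them. For large $m$, an element of $\Fk_m(R)$ lies in $p^kR+R[p^\infty]$ by Step 3, and it vanishes in each $R_\Fp$ by Proposition \ref{ProExamples}(1). So it lies in $p^kR$.
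\end{proof}

\begin{example}\label{ExKoblitz}
We adapt Koblitz's example of an ideal without divided powers \cite[\S3]{BO}. Let
\[R=\BF_p[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\;x_1x_2+x_3x_4-x_5x_6).\]
Set $a=x_1x_2$, $b=x_3x_4$ and $t=\sum_{0<i<p}\frac1p\binom pi a^ib^{p-i}$. A prism $A$ over $R$ has $I=(p)$ and is $p$-torsion-free. Lift the $x_i$ to $A$. Then $a^p$, $b^p$ and $(a+b)^p$ lie in $p^2A$. So $pt\in p^2A$, and $t$ vanishes in $\bar A$.

On the other hand, $t\neq0$ in $R$. Indeed, the map $\BF_p[z]/(z^p)\to\BF_p[x,y]/(x^p,y^p)$, $z\mapsto xy$, is a split injection of modules, as the grading by $\deg_x-\deg_y$ shows. Base changing it along $z\mapsto a$, $b$ and $a+b$ in turn shows that $\BF_p[a,b]/(a^p,b^p)$ embeds in $R$. Hence $R$ does not have enough prisms.
\end{example}

\section{The Sheared Frame}\label{SecSheared}

In this section $R$ is a semiperfectoid $\CO$-algebra with $p^cR=0$. Let $J=\Ker(R^\flat\to R/p)$. The ideals $\vp^s(J)$ define the inverse limit topology of $R^\flat$. Let $H(R)\subset\Ainf(R)$ be the set of elements
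\begin{equation}\label{EqH}
x=\sum_{n\ge0}p^n[x_n^{1/p^n}],\qquad x_n\in\vp^{s_n}(J),\quad s_n\in\BZ,\quad s_n\to\infty.
\end{equation}
In other words, the Witt components $x_n$ are topologically nilpotent and tend to zero. This set is the intersection of the preimages of the ideals $\hW(R^\flat/\vp^s(J))$, so it is an ideal. It is stable under $\vp$, and $px\in H(R)$ implies $x\in H(R)$. Hence
\[Q(R)=\Ainf(R)/H(R)\]
is a $p$-torsion-free $\delta$-ring. In it we have $\xi=d=p$, since $[w]\in H(R)$. Any $x\in\Ker\theta$ can be written as $[x_0]+pa=([x_0]+[w]a)+\xi a$ with $x_0\in J$. Therefore
\begin{equation}\label{EqKer}
\Ker\theta=\xi\Ainf(R)+(H(R)\cap\Ker\theta).
\end{equation}

Let $\theta_\infty:\Ainf(R)\to W(R)$ be the $\delta$-map lifting $\theta$. It sends $[t]$ to $[t^\sharp]$. Since $\theta(\xi)=0$ and $\delta(\xi)$ is a unit, we have $\theta_\infty(\xi)=V(u)$ for a unit $u$ of $W(R)$.

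\begin{lem}\label{LemSurj}
Let $\Fn\subset R^\flat$ be a radical ideal and $\Fa=\theta(W(\Fn))$. Then $\theta_\infty(H(R)\cap W(\Fn))=\hW(\Fa)$. In particular, $\theta_\infty(H(R))=\hW(R)$.
\end{lem}

\begin{proof}
For $i\le n$, the integer $\delta^i(p^n)$ is divisible by $p^{n-i}$. Hence $p^n\in V^{n-c}W(R)$ for $n\ge c$. Take $x$ as in \eqref{EqH}, and set $a_n=(x_n^{1/p^n})^\sharp$. Each $a_n$ is nilpotent, and $a_n^{p^{n-c}}=0$ once $n\geq c$ and $s_n\ge2c$. So each $p^n[a_n]$ lies in $\hW(R)$, and almost all of them vanish. Thus $\theta_\infty(x)\in\hW(R)$. As $W(\Fn)$ is a $\delta$-ideal, it maps into $W(\Fa)$. This proves one inclusion.

For the other, an element of $\Fa$ has the form $y_0^\sharp+\sum_{0<i<c}(w^iy_i)^\sharp$ with $y_i\in\Fn$. If it is nilpotent, then $y_0$ is topologically nilpotent. So any given element of $\hW(\Fa)$ lies in $\hW(\Fb)$, where $\Fb$ is generated by finitely many $t^\sharp$ with $t\in\Fn$ topologically nilpotent. The ideal $\Fb$ is nilpotent, and $\hW(\Fb^j)/\hW(\Fb^{j+1})=\bigoplus_nV^n[\Fb^j/\Fb^{j+1}]$. Let $s$ be a product of $j$ of the elements $t$, and let $a\in\Ainf(R)$. The projection formula gives
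\[\theta_\infty\big(\xi\,\vp^{-1}(\xi)\cdots\vp^{1-n}(\xi)\cdot\vp^{-n}([s]a)\big)=V^n\big(u_n[s^\sharp]\theta_\infty(a)\big)\]
for a unit $u_n$. The arguments on the left lie in $H(R)\cap W(\Fn)$. The elements on the right generate the group $\hW(\Fb^j)/\hW(\Fb^{j+1})$, because $\theta$ is surjective. Descending induction on $j$ finishes the proof.
\end{proof}

\begin{dfn}
Set $K(R)=H(R)\cap\Ker\theta_\infty$ and
\[\Lambda(R)=\Ainf(R)/K(R)\subset W(R)\times Q(R).\]
Let $\Fil\Lambda(R)$ be the kernel of $\Lambda(R)\to R$. On this ideal define
\[\vp_1(y,z)=\big(u^{-1}V^{-1}(y),\,\vp(z)/p\big).\]
\end{dfn}

\begin{lem}\label{LemFrame}
With these data $\Lambda(R)$ is a frame, functorial in $R$. It is derived $p$-complete and killed by $[w]^c$.
\end{lem}

\begin{proof}
We have $\vp_1(\xi a)=\vp(a)$. On the image of $H(R)\cap\Ker\theta$, the map $\vp_1$ takes values in $\hW(R)\times0$, which lies in $\Lambda(R)$ by Lemma \ref{LemSurj}. By \eqref{EqKer}, $\vp_1$ is well defined with values in $\Lambda(R)$. The other frame axioms are clear, and $[w]^c\in K(R)$.

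Next, $K(R)\subset W(J)$. So for $y_m\in K(R)$, the Witt components of $p^my_m$ lie in $\vp^m(J)$, and $\sum_mp^my_m\in K(R)$. Thus $K(R)$ is $p$-complete, and $\Lambda(R)$ is derived $p$-complete.
\end{proof}

\begin{pro}\label{ProPatch}
Let $S\to R$ be a presentation with $S$ $p$-nilpotent, and let $\Fn=\Ker(S^\flat\to R^\flat)$.
\begin{enumerate}
\item The map $\Lambda(S)\to\Lambda(R)$ is surjective, also on $\Fil$. Its kernel is the image of $W(\Fn)$.
\item The ring $S\times_RS$ is a semiperfectoid $\CO$-algebra, and $\Lambda(S\times_RS)=\Lambda(S)\times_{\Lambda(R)}\Lambda(S)$ as frames.
\end{enumerate}
\end{pro}

\begin{proof}
The ideal $J$ is the image of $\Ker\theta$ in $R^\flat$, so $J_S\to J_R$ is surjective. By \eqref{EqH}, so is $H(S)\to H(R)$. Lift $x\in K(R)$ to $\tilde x\in H(S)$. Then $\theta_\infty(\tilde x)\in\hW(\Fa)$, where $\Fa=\Ker(S\to R)$. By Lemma \ref{LemSurj}, we can change $\tilde x$ by an element of $H(S)\cap W(\Fn)$ so that $\theta_\infty(\tilde x)=0$. Hence $K(S)\to K(R)$ is surjective, which gives (1).

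Set $R_1=S\times_RS$. For a $p$-nilpotent ring $C$, the topological monoid $C^\flat$ equals $\varprojlim_{x\mapsto x^p}C$. So $R_1^\flat=S^\flat\times_{R^\flat}S^\flat$ as topological rings. The map $\Ainf(R_1)\to R_1$ is surjective because $\Ker\theta_S\to\Ker\theta_R$ is, so $R_1$ is semiperfectoid. The functors $\Ainf$, $H$ and $K$ commute with this fiber product. Since $K(S)\to K(R)$ is surjective, so does $\Lambda=\Ainf/K$.
\end{proof}

\section{The Initial Prism of a Semiperfectoid Ring}\label{SecInitial}

We keep the assumptions and notation of Section \ref{SecSheared}. Let $B$ be a prism over $R$.

\begin{lem}\label{LemBasic}
The element $d$ is nilpotent in $B/p$. The ring $B$ is $p$-torsion-free and $p$-complete, and the pair $(B,\CN_B)$ is Henselian. The elements $p^{-n}d\,\vp(d)\cdots\vp^{n-1}(d)$ are units of $B[1/p]$, and both they and their inverses form bounded sets.
\end{lem}

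\begin{proof}
We have $p^c=dy$ for some $y\in B$. Suppose that a prime $\Fq$ of $B$ contains $p$ but not $d$, and let $C$ be the perfection of $B/\Fq$. Consider the relation $p^c=dy$ in $W(C)$. As $C$ is a domain in which $d\neq0$, it forces $p^c\mid y$. So $d$ is a unit of $W(C)$, which is impossible because $d$ lies in the Jacobson radical of $B$. Hence $p$ divides a power of $d$.

It follows that $B$ is $p$-torsion-free and $p$-complete, and that the elements of $\CN_B$ are nilpotent modulo $p$. Also $[w]$ is nilpotent modulo $p^2$, so $\vp^n(d)\in pB^\times$ for large $n$. Finally, every $\vp^n(d)$ divides $p^c$.
\end{proof}

Let $j:B\to W(\bar B)$ be the $\delta$-map lifting the projection, and set $\theta_\infty=j\circ\vp$. On $\Ainf(R)$ this is the previous map $\theta_\infty$, followed by $W(R)\to W(\bar B)$. In particular $j(d)=V(u)$. So for $x\in\CN_B$,
\begin{equation}\label{EqV}
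\theta_\infty(x)=j(d)\,j(\vp_1x)=V\big(u\,\theta_\infty(\vp_1x)\big).
\end{equation}
The ideal $\CN_B$ is the preimage of $VW(\bar B)$ under $\theta_\infty$. It follows that $\Ker(\theta_\infty|_B)$ is the set of $x\in B$ for which all iterates $\vp_1^n(x)$ are defined.

Define
\[Z(B)=\{x\in B\mid p^{-n}\vp^n(x)\to0\text{ in }B[1/p]\},\qquad L_0(B)=Z(B)\cap\Ker\theta_\infty .\]

\begin{lem}\label{LemZ}\leavevmode
\begin{enumerate}
\item Both $Z(B)$ and $L_0(B)$ are $\delta$-ideals, and $\vp_1(Z(B)\cap\CN_B)\subset Z(B)$.
\item $L_0(B)=\{x\in\Ker\theta_\infty\mid\vp_1^n(x)\to0\}$, and this ideal is $p$-complete.
\item The image of $H(R)$ in $B$ lies in $Z(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $Z(B)$ is a $\vp$-stable ideal, and $px\in Z(B)$ implies $x\in Z(B)$. Since $d$ divides $p^c$, this gives (1). The description of $L_0(B)$ follows from the last assertion of Lemma \ref{LemBasic}. It shows that $\sum_mp^my_m\in L_0(B)$ whenever all $y_m\in L_0(B)$, which proves (2).

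For $t\in J$ we have $[t]^c\in\Ker\theta$, so $[t]^{pc}\in dB$. Hence there is an $e$ such that $[t]^{p^e}\in pB$ for all $t\in J$. Take $x$ as in \eqref{EqH} and fix $m$. We show that for large $n$, every term of
\[\vp^n(x)=\sum_ip^i[x_i^{p^{n-i}}]\]
is divisible by $p^{n+m}$. This is clear for $i\ge n+m$. Set $r=n-i+s_i-e$. If $r\ge0$, the $i$-th term is divisible by $p^{i+p^r}$. If $i<n+m$ and $s_i\ge e+m$, then $p^r\ge r\ge n+m-i$, as needed. Only finitely many $i$ have $s_i<e+m$, and for each of them $p^r\ge n+m$ when $n$ is large.
\end{proof}

We call an ideal $L\subset\Fil A$ of a frame \emph{$\vp_1$-nilpotent} if it is $p$-complete and stable under $\vp_1$, and each of its elements is sent into $pL$ by some power of $\vp_1$. The following result is the key step of the paper.

\begin{thm}\label{ThmKey}
Assume that $R$ has enough prisms. There is a surjective morphism of frames $\rho:\prism_R\to\Lambda(R)$ under $\Ainf(R)$, functorial in $R$, whose kernel $L(R)$ is $\vp_1$-nilpotent.
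\end{thm}

\begin{proof}
Write $A=\prism_R$ and $L_0=L_0(A)$. By hypothesis $R\subset\bar A$, so $W(R)\subset W(\bar A)$. Let
\[C=\Ainf(R)+(L_0\times0)\subset A\times Q(R),\]
where $\Ainf(R)$ is mapped diagonally. This is a $\delta$-subring, since $L_0\times0$ is a $\delta$-ideal. An element of $\Ainf(R)$ maps into $L_0\times0$ if and only if it lies in $K(R)$. Here we use Lemma \ref{LemZ}(3) and the inclusion $W(R)\subset W(\bar A)$. So there is an exact sequence
\[0\to L_0\to C\to\Lambda(R)\to0.\]

We claim that $C$ is a prism over $R$. It is derived $(p,d)$-complete, because $L_0$ and $\Lambda(R)$ are. It is $d$-torsion-free, because $A$ and $Q(R)$ are. We must show that $\vp(x)\in dC$ for all $x\in\Ker\theta$; taking $x=p^c$ then gives boundedness. By \eqref{EqKer} we may assume that $x\in H(R)$. Let $y=\vp_1(x)\in A$. By Lemma \ref{LemZ}, $y\in Z(A)$. By \eqref{EqV} and Lemma \ref{LemSurj},
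\[\theta_\infty(y)=u^{-1}V^{-1}\theta_\infty(x)\in\hW(R).\]
Using Lemma \ref{LemSurj} again, choose $z\in H(R)$ with $\theta_\infty(z)=\theta_\infty(y)$. Then $y-z\in L_0$, so $(y,0)=z+(y-z,0)$ lies in $C$. Since $\vp(x)$ vanishes in $Q(R)$, we have $\vp(x)=d\cdot(y,0)$ in $C$. This proves the claim.

As $A$ is initial, there is a unique map of prisms $A\to C$, and it is a section of the projection $C\to A$. Let $\rho$ be the composite $A\to C\to\Lambda(R)$. It is surjective because $\Ainf(R)\to\Lambda(R)$ is, and it is functorial because $C$ is. Its component in $W(R)$ is $\theta_\infty$. Therefore $\CN_A=\rho^{-1}(\Fil\Lambda(R))$. Moreover, $\rho$ commutes with $\vp_1$, by \eqref{EqV} in the first component and by torsion-freeness in the second.

The kernel $L=L(R)$ lies in $L_0$ and is stable under $\vp_1$. It is derived $p$-complete and $p$-torsion-free, hence $p$-complete. Let $x\in L$. There is an $n$ such that $\vp_1^{n+i}(x)\in pA$ for all $i\ge0$. Set $y=\vp_1^n(x)/p\in A$. All iterates $\vp_1^i(y)$ are defined, so $\theta_\infty(y)=0$. The image of $y$ in $Q(R)$ is killed by $p$, so it vanishes too. Thus $\vp_1^n(x)\in pL$.
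\end{proof}

\section{Classification over \texorpdfstring{$p$}{p}-Nilpotent Semiperfectoid Rings}\label{SecNilpotent}

Let $\mathcal S$ be the category of $p$-nilpotent semiperfectoid $\CO$-algebras with enough prisms. For $R\in\mathcal S$, evaluation at the initial prism identifies $\DM^{\mathrm{adm}}(R)$ with $\Win(\prism_R)$. Consider the composite
\[\Phi_R:\BT(R)\xrightarrow{\ \CM_\prism\ }\Win(\prism_R)\xrightarrow{\ \rho^*\ }\Win(\Lambda(R)).\]
It is additive, contravariant and compatible with base change in $R$. By Theorem \ref{ThmKey} and Lemma \ref{LemLift}, $\rho^*$ is fully faithful.

\begin{thm}\label{ThmNilpotent}
For $R\in\mathcal S$, both $\Phi_R$ and $\CM_\prism$ are anti-equivalences.
\end{thm}

\begin{proof}
It is enough to treat $\Phi_R$. A homomorphism $f$ is encoded by the automorphism $\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$ of a direct sum. So it is enough to prove that $\Phi_R$ is essentially surjective and bijective on isomorphisms.

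By Lemma \ref{LemPres}, choose a presentation $S\to R$ with $S$ qrsp and $p$-nilpotent. Then $S\in\mathcal S$, and $\Phi_S$ is fully faithful by Theorem \ref{ThmALB}. The ring $R_1=S\times_RS$ is a subring of $S\times S$, so it has enough prisms. By Proposition \ref{ProPatch} it lies in $\mathcal S$. We prove each of the following steps for all rings in $\mathcal S$ before passing to the next.

\emph{Step 1: $\Phi_R$ is essentially surjective.} The ring $\prism_S$ is Henselian along the kernel of $\prism_S\to S$, and $S$ is Henselian along the kernel of $S\to R$. So $\prism_S$ is Henselian along the kernel of $\prism_S\to R$, and hence along the smaller kernel of the surjection $\prism_S\to\Lambda(R)$. Thus any triple $(M_1,M_0,\Psi)$ over $\Lambda(R)$ lifts to $\prism_S$. The lifted window comes from $\BT(S)$ by Theorem \ref{ThmALB}.

\emph{Step 2: every isomorphism $\alpha:\Phi_R(G')\to\Phi_R(G)$ comes from an isomorphism $G\to G'$.} Lift $G$ and $G'$ to $\tilde G$ and $\tilde G'$ over $S$, with windows $M$ and $M'$ over $\Lambda(S)$. Using a normal decomposition of $M'$, lift $\alpha$ to a linear map $M'\to M$ that respects $\Fil$. By Nakayama's lemma it is an isomorphism of filtered modules. So $M$ and $M'$ are given by triples $(M_1,M_0,\Psi)$ and $(M_1,M_0,\Psi')$, where $\Psi$ and $\Psi'$ agree over $\Lambda(R)$ and $\alpha$ is the identity.

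By Proposition \ref{ProPatch}(2), the pair $(\Psi,\Psi')$ defines a window over $\Lambda(R_1)$. By Step 1 for $R_1$, it comes from some $G_1\in\BT(R_1)$. Since $\Phi_S$ is fully faithful, the two base changes of $G_1$ to $S$ are identified with $\tilde G$ and $\tilde G'$, compatibly with their windows. These two base changes agree over $R$. The resulting isomorphism $G\to G'$ induces $\alpha$.

\emph{Step 3: an automorphism $f$ of $G\in\BT(R)$ with $\Phi_R(f)=1$ is trivial.} Lift $G$ to $\tilde G$ over $S$. Milnor patching for finite projective modules applies to each $\tilde G[p^n]$. So we can glue two copies of $\tilde G$ along $f$, or along the identity, to obtain $G_f$ and $G_{\mathrm{id}}$ in $\BT(R_1)$. By Proposition \ref{ProPatch}(2), the pair $(1,1)$ is an isomorphism between their windows. By Step 2 for $R_1$, it comes from an isomorphism $G_{\mathrm{id}}\to G_f$. This is a pair $(f_1,f_2)$ of automorphisms of $\tilde G$ with $\Phi_S(f_i)=1$ and $ff_1=f_2$ over $R$. Since $\Phi_S$ is faithful, $f_1=f_2=1$. Hence $f=1$.
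\end{proof}

\section{Generalizing to \texorpdfstring{$p$}{p}-Complete Rings}\label{SecGeneral}

\begin{pro}\label{ProAdic}
Let $R$ be a semiperfectoid $\CO$-algebra with enough prisms. Then $\CM_\prism:\BT(R)\to\DM^{\mathrm{adm}}(R)$ is an anti-equivalence.
\end{pro}

\begin{proof}
The rings $R_m=R/\Fk_m(R)$ lie in $\mathcal S$, and the towers $(R_m)$ and $(R/p^k)$ are pro-isomorphic. Set $\Lambda_k=\Lambda(R/p^k)$. Evaluation at $\prism_{R_m}$ for large $m$, followed by base change to $\Lambda_k$, defines a functor
\[T:\DM^{\mathrm{adm}}(R)\to\varprojlim_k\Win(\Lambda_k).\]
By Theorem \ref{ThmNilpotent}, $T\circ\CM_\prism$ is an anti-equivalence. It therefore suffices to prove two assertions:
\begin{enumerate}
\item[(a)] $T$ is faithful;
\item[(b)] if $T(\CM)\cong T(\CM')$, then $\CM\cong\CM'$.
\end{enumerate}

Choose a presentation $S\to R$ with $S$ qrsp and $p$-torsion-free. Set $S_k=S/p^k$ and $\Fn=\Ker(S^\flat\to R^\flat)$. Let $B$ be a prism over $R$, and choose $c\ge1$ such that $p^c$ kills $\bar B[p^\infty]$. Take $k\ge2c$, and $m\geq k$ with $\Fk_m(R)\subset p^kR$.

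\emph{Step 1: truncating $B$.} Let $\Fw_k$ be the $p$-adic closure of $[w]^kB$, and set $B_k=B/\Fw_k$. This is a $p$-complete $\delta$-ring, and $B=\varprojlim_kB_k$. We claim that $\vp_1(\CN_B\cap\Fw_k)\subset\Fw_k$.

For every $n\ge1$, an element $x$ of this intersection can be written as $[w]^kb+\xi^na$. Then $[w]^kb\in\CN_B$. As $[w]^p\equiv p$ modulo $d$, this means that $p^k\vp(b)=0$ in $\bar B$. Hence $p^c\vp(b)=0$ in $\bar B$, that is, $[w]^{pc}\vp(b)\in dB$. Therefore
\[\vp_1(x)\in[w]^{p(k-c)}B+d^{n-1}B.\]
Since $p(k-c)\ge k$ and $n$ is arbitrary, the claim follows. So $B_k$ is a frame, with $\Fil B_k$ the image of $\CN_B$.

\emph{Step 2: a frame morphism $\prism_{S_k}\to B_k$.} By Proposition \ref{ProBS}(2), $\bar\prism_S$ is $p$-torsion-free. So $C_k=\prism_S/[w]^{pk}$ is $d$-torsion-free, and it is a prism over $S_k$ with $\bar C_k=\bar\prism_S/p^k$. The image of $\vp:\prism_S\to\bar\prism_S$ is $S$ \cite[\S1.2]{ALB}, and $S_k$ embeds in $\bar C_k$. Hence $\CN_{C_k}$ is the image of $\CN_{\prism_S}+[w]^k\prism_S$. In $C_k$, the map $\vp_1$ kills $[w]^kC_k$. It follows that $\prism_S\to B$ induces a frame morphism $C_k\to B_k$. We compose it with the canonical map $\prism_{S_k}\to C_k$.

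\emph{Step 3: a common thickening.} Let $E$ be the image of $\prism_{S_k}$ in $B_k\times\Lambda_k$. The ideal $W(\Fn)$ maps to zero in $E$. The kernel of $\prism_{S_k}\to R/p^k$ is $\CN_{\prism_{S_k}}+W(\Fn)$. So $E$ is a subframe of $B_k\times\Lambda_k$, with $\Fil E=\Ker(E\to R/p^k)$.

By Theorem \ref{ThmKey} and Proposition \ref{ProPatch}(1), the map $E\to\Lambda_k$ is surjective, and its kernel is the image of $L(S_k)$. This kernel lies in $B_k\times0$, so it is $p$-adically separated. Being a separated quotient of $L(S_k)$, it is $\vp_1$-nilpotent. By Lemma \ref{LemLift},
\begin{equation}\label{EqFF}
\Win(E)\to\Win(\Lambda_k)\text{ is fully faithful.}
\end{equation}

\emph{Step 4: a prism mapping to $E$.} Set $B''=B\times\prism_{R_m}$, and let $B'\subset B''$ be the preimage of $E$ under $B''\to B_k\times\Lambda_k$. We check \eqref{EqPrism} for $B'$. It is a $d$-torsion-free $\delta$-subring. It is derived complete, as the kernel of a map $B''\to(B_k\times\Lambda_k)/E$ of derived complete $\Ainf(S)$-modules. It contains the image of $\prism_S$, so $\vp(\Ker\theta_R)\subset dB'$, because $\Ker\theta_S\to\Ker\theta_R$ is surjective.

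For boundedness, note that $[w]^kB''\subset B'$. Let $p^{c'}$ kill $\bar B''[p^\infty]$, and let $x\in B'$ be $p$-power torsion modulo $d$. Then $p^{c'}x=dy$ with $y\in B''$. So modulo $dB'$ we have $p^{k+c'}x\equiv d\,[w]^{pk}y\equiv0$. Thus $B'$ is a prism over $R$, and $B'\to E$ is a frame morphism.

\emph{Step 5: conclusion.} For $\CM\in\DM^{\mathrm{adm}}(R)$, let $\CM_E$ be the base change of the window $\CM(B')$ to $E$. Its base change to $B_k$ is $\CM(B)\otimes_BB_k$. Its base change to $\Lambda_k$ is the $k$-th component of $T(\CM)$.

Let $\alpha:T(\CM)\to T(\CM')$ be a morphism. By \eqref{EqFF}, its $k$-th component lifts uniquely to $\CM_E\to\CM'_E$. This gives an $F$-equivariant map
\[\alpha_{B,k}:\CM(B)\otimes_BB_k\to\CM'(B)\otimes_BB_k.\]
The rings $E$ and $B'$ are functorial in $B$ and compatible with increasing $k$ and $m$. By uniqueness of the lift, the maps $\alpha_{B,k}$ do not depend on $m$ and are compatible with changes of $B$ and $k$. Their limits over $k$ form a morphism of Dieudonn\'e crystals $\tilde\alpha:\CM\to\CM'$. The assignment $\alpha\mapsto\tilde\alpha$ respects identities and composition, which proves (b). If $\alpha=T(\beta)$, then $\tilde\alpha=\beta$ by uniqueness, which proves (a).
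\end{proof}

\begin{thm}\label{ThmMain}
Let $R$ be a $p$-complete ring with enough prisms. Then $\CM_\prism:\BT(R)\to\DM^{\mathrm{adm}}(R)$ is an anti-equivalence. A Dieudonn\'e crystal over $R$ is admissible as soon as it becomes admissible over one root cover.
\end{thm}

\begin{proof}
Let $R\to R'$ be a root cover. By Lemma \ref{LemOnePrism}, all terms of its completed \v Cech nerve have enough prisms. So Proposition \ref{ProAdic} applies to them. By Lemma \ref{LemDescent}, $\CM_\prism$ is an anti-equivalence from $\BT(R)$ to the category of Dieudonn\'e crystals that become admissible over $R'$. By the same lemma, all these crystals are admissible.
\end{proof}

For $p$-nilpotent rings we can describe $\DM^{\mathrm{adm}}(R)$ with no hypothesis.

\begin{thm}\label{ThmSharp}
Let $R$ be a ring with $p^mR=0$, and set $\Fk=\Fk_m(R)$. Then $\DM^{\mathrm{adm}}(R)$ is anti-equivalent to $\BT(R/\Fk)$, and $\CM_\prism$ corresponds to reduction modulo $\Fk$. It is fully faithful only if $\Fk=0$.
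\end{thm}

\begin{proof}
The rings $R$ and $R/\Fk$ have the same prismatic site and the same admissible crystals, and $R/\Fk$ has enough prisms. This gives the first assertion.

Assume that $\BT(R)\to\BT(R/\Fk)$ is fully faithful, and let $t\in\Fk$. By Proposition \ref{ProExamples}(2), $t$ is nilpotent. So $q=1+t$ satisfies $q^{p^r}=1$ for some $r$. Consider the Kummer extension
\[0\to\mu_{p^\infty}\to E_q\to\BQ_p/\BZ_p\to0,\]
whose splittings are the compatible systems of $p$-power roots of $q$. Over $R/\Fk$ it has the splitting $(1,1,\dots)$. By full faithfulness this lifts to a splitting $(q_n)$ over $R$, with $q_n\in1+\Fk$. The system $(q_n^{p^r})$ defines a homomorphism $\BQ_p/\BZ_p\to\mu_{p^\infty}$ that is trivial modulo $\Fk$, and is therefore trivial. Taking $n=r$ gives $q=1$. So $t=0$.
\end{proof}

\begin{rmk}
Hedayatzadeh and Partofard \cite[\S6]{HP} ask whether transversal prisms suffice for thickenings of quasi-syntomic rings. Without a flatness hypothesis they do not. Every transversal prism over $\CO[\epsilon]/(\epsilon^2,p\epsilon)$ kills $\epsilon$. The argument above, with $t=\epsilon$, shows that the restriction of $\CM_\prism$ to these prisms is not fully faithful.
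\end{rmk}

\section{Relation with Crystalline Dieudonn\'e Theory}\label{SecCrys}

Let $\kappa$ be a perfect field of characteristic $p$. Let $P=W(\kappa)[x_1,\dots,x_n]$ with $\vp(x_i)=x_i^p$, and let $R=P/\Fa$ with $p\in\Fa$. Let $D$ be the $p$-completion of
\[P[f^j/j!:f\in\Fa,\ j\ge1]\subset P[1/p].\]
Both $\vp(f^j/j!)$ and $(f^j/j!)^p$ are divisible by $p$ in this ring. So $D$ is a $p$-torsion-free $\delta$-ring, and $\vp$ induces a map $R\to D/p$. If $R$ has enough prisms, the proof below shows that this map is injective. Then the Frobenius $D\to D/p$ factors as $D\to R\to D/p$.

\begin{dfn}
Assume that $R$ has enough prisms. A \emph{Dieudonn\'e module with connection} over $D$ is a triple $(M,\nabla,F)$, where
\begin{enumerate}
\item $M$ is a finite projective $D$-module;
\item $\nabla:M\to M\otimes_P\Omega^1_{P/W(\kappa)}$ is an integrable, topologically quasi-nilpotent connection;
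\item $F:\vp^*M\to M$ is a horizontal map whose image contains $pM$.
\end{enumerate}
An \emph{admissible filtration} is a direct summand $N\subset M\otimes_DR$ such that $N\otimes_RD/p$ is the kernel of $F$ on $\vp^*M/p=(M\otimes_DR)\otimes_RD/p$.
\end{dfn}

\begin{thm}\label{ThmCrys}
Assume that $R$ has enough prisms, for example that $R$ is reduced. Then $G\mapsto\CM_\prism(G)(D)$ is an anti-equivalence from $\BT(R)$ to the category of Dieudonn\'e modules with connection over $D$ that have an admissible filtration.
\end{thm}

\begin{proof}
Let $P'=W(\kappa)[x_i^{1/p^\infty}]$. Then $R'=R\otimes_PP'$ is a root cover of $R$. Set $D'=D\mathbin{\widehat\otimes}_PP'$. As in \eqref{EqPrism}, a prism over $R'$ is a $p$-complete and $p$-torsion-free $\delta$-$P'$-algebra $B$ with $\vp(\Fa)\subset pB$. In such a ring the elements of $\Fa$ have all divided powers \cite[Lemma 2.35]{BS}. Since $P'$ is free over $P$, it follows that $D'=\prism_{R'}$. In particular, $R\subset R'$ embeds in $D'/p$, and hence in $D/p$.

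Apply the same construction to $P^{\otimes(r+1)}\to R$, and call the resulting rings $D(r)$ and $D'(r)$. Then $D'(r)$ is the initial prism of the $r$-th term of the \v Cech nerve of $R\to R'$. The groupoid $\Spf D'(\bullet)$ is the restriction of the groupoid $\Spf D(\bullet)$ along the faithfully flat map $\Spf D'\to\Spf D$. By Lemma \ref{LemDescent} and flat descent, Dieudonn\'e crystals over $R$ are thus the same as pairs $(M,F)$ over $D$ with a descent datum over $D(\bullet)$. Each $D(r)$ is a completed divided power polynomial algebra over $D$. So Taylor's formula identifies these descent data with integrable, topologically quasi-nilpotent connections, as in \cite[\S4]{BO}.

It remains to compare the two admissibility conditions. By Theorem \ref{ThmMain}, the crystal is admissible if and only if $M'=M\otimes_DD'$ is a window. A normal decomposition $M'=M_1\oplus M_0$ gives an admissible filtration $M_1\otimes_{D'}R'$ over $R'$. Conversely, lift an admissible filtration over $R'$ and a complement to a decomposition $M'=M_1\oplus M_0$. Then $\Psi=p^{-1}F|_{\vp^*M_1}\oplus F|_{\vp^*M_0}$ is defined. If $pm=F(y)$, then $y\in\vp^*M_1\oplus p\vp^*M_0$, so $m$ lies in the image of $\Psi$. Hence $\Psi$ is an isomorphism, and $M'$ is a window.

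Finally, an admissible filtration is unique over $R'$ and over $R'\otimes_RR'$, because these rings embed in $D'/p$ and $D'(1)/p$. So an admissible filtration over $R'$ descends to $R$.
\end{proof}

\begin{rmk}
By \cite[\S4.3]{ALB}, the module $\CM_\prism(G)(D)$ is the value of the crystalline Dieudonn\'e crystal of $G$ on the divided power thickening $D\to R$. So the functor in Theorem \ref{ThmCrys} is Grothendieck's, evaluated on the torsion-free envelope.
\end{rmk}

\appendix

\section{The Unique Lifting Lemma}\label{AppLift}

The following is a variant of \cite[Theorem 3.2]{La1}. We include the proof because our quotient frames need not be $p$-adically separated.

\begin{lem}\label{LemLift}
Let $A$ be a frame and $L\subset\Fil A$ a $\vp_1$-nilpotent $\delta$-ideal. Then $\Win(A)\to\Win(A/L)$ is fully faithful.
\end{lem}

\begin{proof}
Let $M$ and $M'$ be windows over $A$, and describe $M$ by a triple $(M_1,M_0,\Psi)$. For a linear map $\alpha:M\to M'$ that respects $\Fil$, define a linear map $U(\alpha):M\to M'$ by
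\[U(\alpha)\circ\Psi=F_1'\circ\alpha|_{M_1}\oplus F'\circ\alpha|_{M_0}.\]
Then $\alpha$ is a morphism of windows if and only if $U(\alpha)=\alpha$.

A morphism over $A/L$ lifts to a linear map $\alpha_0$ that respects $\Fil$. The other lifts are the maps $\alpha_0+\beta$ with $\beta\in X:=\Hom(M,LM')$, and we have $U(\alpha_0)-\alpha_0\in X$. So it suffices to show that $1-U$ is bijective on $X$.

Each $\beta\in X$ takes values in $\sum_ix_iM'$ for finitely many $x_i\in L$. Then $U^n(\beta)$ takes values in $\sum_i\vp_1^n(x_i)M'$. Hence $U^n(\beta)\to0$ in the $p$-complete group $X=L\otimes_A\Hom(M,M')$, and $\sum_nU^n$ is inverse to $1-U$.
\end{proof}

\end{document}
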